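\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}

\title{Periodic points of bounded algebraic degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Silverman showed that a H\'enon map over a number field has finitely many periodic points of degree at most $D$. The same is now known, on a suitable open set, for all cohomologically hyperbolic rational maps. The proofs bound the height, and give $\exp(O(D^2))$ for the number of points. We show that this number is at most a power of $D$. For H\'enon maps the exponent is absolute, and the bound is also polynomial in the degree and the logarithmic height of the map. Hence almost all their points of period $n$ have degree exponential in $n$.

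\medskip
\noindent{\bf R\'esum\'e. Points p\'eriodiques de degr\'e alg\'ebrique born\'e.}
Pour une application rationnelle cohomologiquement hyperbolique d\'efinie sur un corps de nombres, nous majorons par une puissance de $D$ le nombre des points p\'eriodiques de degr\'e au plus $D$ dont l'orbite reste dans un ouvert convenable. Pour les applications de H\'enon, l'exposant est absolu, et presque tous les points de p\'eriode $n$ sont de degr\'e exponentiel en $n$.
\end{abstract}

\section{Silverman's theorem and the number of periodic points}

We fix an embedding $\Qb\subset\C$, and take all varieties and maps over $\Qb$. For a point $x$ of a projective or affine space, let $\deg x:=[\Q(x):\Q]$, and let $h(x)$ be its absolute logarithmic Weil height. Silverman \cite{Si} proved that the periodic points of a quadratic H\'enon map have bounded height. This was extended to regular automorphisms of $\A^N$ by Denis \cite{De} and Marcello \cite{Mar}, and to surface automorphisms of positive entropy, away from their periodic curves, by Kawaguchi \cite{Ka1}.

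These maps belong to a larger class. Let $f$ be a dominant rational self-map of a smooth projective variety $X\subset\PP^M$ of dimension $N\ge1$. Put $\deg_i f:=(f^*\OO(1))^i\cdot\OO(1)^{N-i}$, computed on a resolution of the graph of $f$. The dynamical degrees $\lambda_i:=\lim_{n\to\infty}(\deg_i f^n)^{1/n}$, $0\le i\le N$, exist by \cite{DS}. The map is {\em cohomologically hyperbolic} if one of them is strictly larger than all the others. In this case there is a nonempty Zariski open set $U$ such that the periodic orbits contained in $U$ have bounded height; see Matsuzawa and Sano \cite[Thm 1.8]{MS}, and \cite{MW} for earlier cases. The union of these orbits is Zariski dense, by a theorem of Xie \cite{Xi}.

Northcott's theorem now shows that there are at most $\exp(O(D^2))$ such periodic points of degree at most $D$. The example of roots of unity suggests that a power of $D$ should suffice. The difficulty is that the points need not lie in a common field of small degree. Progress on this problem, and on the related problem of large Galois orbits, has concerned polarized endomorphisms. Boxall, Jones and Schmidt \cite{BJS} used point counting to bound degrees from below for polynomials in one variable. Yap \cite{Ya} used quantitative equidistribution to count periodic points of degree at most $D$ for certain polynomial endomorphisms of $\PP^2$; see also Yap and Dinh \cite{YD} for fields of periodic points in higher dimension. We know of no earlier polynomial bound for H\'enon maps. The following result gives one for all cohomologically hyperbolic maps.

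\begin{theorem}\label{thm1}
Let $f$ be a cohomologically hyperbolic rational self-map of $X$. There are a nonempty Zariski open set $U\subset X$ and constants $C,\kappa$ such that, for all $D,H\ge1$:

\noindent{\rm(i)} at most $CD^\kappa$ periodic points $x$ with orbit in $U$ satisfy $\deg x\le D$;

\noindent{\rm(ii)} at most $C(DH)^\kappa$ preperiodic points $x$ with orbit in $U$ satisfy $\deg x\le D$ and $h(x)\le H$.
\end{theorem}
Applying (i) to the points of a single cycle, we see that a point of exact period $n$ with orbit in $U$ has degree at least a constant times $n^{1/\kappa}$. It is asked in \cite[Question 1.11]{MS} whether the preperiodic orbits in $U$ defined over a given number field are finite in number. We do not decide this, but (ii) shows that their counting function is at most a power of the logarithmic height.

The only property of $f$ that we need is a height inequality. In this form the result allows us to identify $U$ in the classical cases.

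\begin{theorem}\label{thm2}
Let $F$ be a dominant rational self-map of $X$, which is defined and has finite fibers on a nonempty Zariski open set $U$. Assume that, for some $\theta>2$ and $c\ge0$,
\begin{equation}\label{eq1}
h(F^2(x))+h(x)\ge\theta\,h(F(x))-c\qquad\text{whenever } x,F(x)\in U(\Qb).
\end{equation}
Then {\rm(i)} and {\rm(ii)} hold for $F$ and this set $U$, with suitable $C$ and $\kappa$.
\end{theorem}
Recall that a polynomial automorphism $f$ of $\A^N$ of degree at least $2$ is {\em regular} if the indeterminacy sets of $f$ and $f^{-1}$ in $\PP^N$ are disjoint.

\begin{corollary}\label{cor3}
A regular automorphism of $\A^N$ has at most $CD^\kappa$ periodic points of degree at most $D$. The same holds for a positive entropy automorphism of a smooth projective surface, outside its finitely many periodic curves. Here $C$ and $\kappa$ do not depend on $D$.
\end{corollary}

We next make the dependence on the map explicit. A {\em H\'enon map} of degree $d$ over a number field $K$ is a composition $f=f_t\circ\dots\circ f_1$, where
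\[
f_i(x,y)=(y,\,p_i(y)-a_ix),\qquad a_i\in K^*,\quad p_i\in K[y],\quad d_i:=\deg p_i\ge2,\quad d=d_1\cdots d_t.
\]
Let $h(f)$ be the height of the affine point formed by the $a_i$ and the coefficients of the $p_i$.

\begin{theorem}\label{thm4}
There is an absolute constant $\kappa$ such that, for every H\'enon map $f$ of degree $d$ over a number field $K$ and every $D\ge1$,
\[
\#\{z\in\A^2(\Qb): z\text{ is periodic},\ [K(z):\Q]\le D\}\le\bigl(dD(1+h(f))\bigr)^{\kappa}.
\]
\end{theorem}
The uniform boundedness conjecture for H\'enon maps, stated by Ingram in \cite{Be}, predicts a bound that does not involve $h(f)$. Our method does not remove this factor.

The map $f^n$ has at most $d^n$ fixed points \cite{FM}, and their number is asymptotic to $d^n$ \cite{BLS}. Each has degree at most $d^n$ over $K$. Thus the number of periodic points of degree at most $D$ grows at least linearly, and its logarithm has the exact order $\log D$. We have not determined the best exponent.

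\begin{corollary}\label{cor5}
There is an absolute constant $\eta>0$ with the following property. If $f$ is a H\'enon map of degree $d$ over $K$, then all but $O(d^{n/2})$ fixed points $z$ of $f^n$ satisfy $[K(z):\Q]>d^{\eta n}$. The fixed points of $f^n$ form $O(d^{(1-\eta)n})$ Galois orbits over $K$. The implied constants depend on $f$ and $K$.
\end{corollary}

We now describe the method. Consider the graph of an iterate of order comparable to $\log D$. Its degree is bounded by a power of $D$, and periodic points of {\em all} periods give points of bounded height on it. On the other hand, hyperbolicity forces every curve on the graph to have large degree. We combine these facts with the following covering theorem, in which subvarieties may be single points.

\begin{theorem}\label{thm6}
For every $n$ there is $\kappa_0=\kappa_0(n)$ with the following property. Let $V\subset\PP^n$ be an irreducible variety of degree $\delta$, and let $D,H\ge2$. The points $x\in V(\Qb)$ with $\deg x\le D$ and $h(x)\le H$ lie on at most $(\delta DH)^{\kappa_0}$ irreducible subvarieties of $V$, each of degree at most $(DH)^{\kappa_0}$.
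\end{theorem}
What matters is that the last bound does not involve $\delta$. The proof is a version of the determinant method of Bombieri and Pila \cite{BP}, based on the parametrization theorem of Binyamini and Novikov \cite{BN}; see \cite[Thm 6]{BN} for rational points. Interpolation of all points of degree at most $D$ at once, at a cost polynomial in $D$, is not new. It appears in work of Masser \cite{Ma}, and of Binyamini, Novikov and Zak \cite{BNZ} on Wilkie's conjecture; see also \cite[\S5]{BCN}. We include a complete proof of the form that we need.

\section{Proofs}

The proof of Theorem \ref{thm6} is given last, and does not depend on the other results.

\medskip
\noindent{\em Proof of Theorem \ref{thm1}.} By Theorem \ref{thm2}, it is enough to establish \eqref{eq1} for an iterate $F=f^\ell$. Such an inequality is due to Matsuzawa and Wang \cite[\S3]{MW}; see also Xie \cite{Xi}. We recall the argument. It rests on Siu's inequality \cite[Thm 2.2.15]{La}: if $A,B$ are nef classes on a projective variety of dimension $r$ and $A^r>rA^{r-1}B$, then $A-B$ is big. In particular, $r(A^{r-1}B/A^r)A-B$ is pseudo-effective whenever $A^r>0$.

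Let $\pi:X'\to X$ be a birational morphism from a smooth projective variety, such that $F\circ\pi$ and $F^2\circ\pi$ are morphisms. The line bundles $L_j:=(F^j\circ\pi)^*\OO(1)$, $j=0,1,2$, are big and globally generated. For $1\le j\le N-1$, the intersection of $j-1$ general members of $|L_2|$ is irreducible by Bertini's theorem. Siu's inequality on this intersection gives, for any product $G$ of $N-j$ nef classes,
\[
L_2^j\cdot G\le N\,\frac{L_2^jL_1^{N-j}}{L_2^{j-1}L_1^{N-j+1}}\;L_2^{j-1}L_1\cdot G.
\]
Let $0\le i\le N-1$, and apply this for $j=i,i-1,\dots,1$. Since $L_2^iL_1^{N-i}/L_1^N=\deg_iF/\deg X$ by the projection formula, we obtain
\[
L_2^iL_1L_0^{N-1-i}\le N^N\deg_iF\,\deg_{i+1}F.
\]
Let $\lambda_p$ be the largest dynamical degree. Then
\[
(L_0+L_2)^N\ge\deg_pF^2,\qquad (L_0+L_2)^{N-1}L_1\le(2N)^N\max_{0\le i<N}\deg_iF\,\deg_{i+1}F.
\]
As $\lambda_i\lambda_{i+1}<\lambda_p^2$ for every $i$, the ratio of the two left-hand sides exceeds $3N$ when $\ell$ is large. Fix such an $\ell$. Then $L_0+L_2-3L_1$ is big, so a multiple of it is linearly equivalent to an effective divisor $Z$. The height attached to $Z$ is bounded below outside $Z$ \cite[Thm B.3.2]{HS}. Choose a nonempty open set $U\subset X\setminus\pi(Z)$ over which $\pi$ is an isomorphism, and on which $f$ and $F$ are defined and have finite fibers. Then \eqref{eq1} holds with $\theta=3$. A periodic or preperiodic point of $f$ with orbit in $U$ has the same property for $F$.

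\medskip
\noindent{\em Proof of Theorem \ref{thm2}.} Let $x$ be preperiodic with orbit in $U$. The numbers $h_j:=h(F^j(x))$, $j\ge0$, take finitely many values. If their maximum is attained at some $j\ge1$, then \eqref{eq1} gives $2h_j\ge\theta h_j-c$. Hence
\begin{equation}\label{eq2}
h_j\le\max\bigl(h_0,\,c/(\theta-2)\bigr),\qquad j\ge0.
\end{equation}
For periodic $x$ the maximum is always attained at some $j\ge1$, so that $h(x)\le c/(\theta-2)$. Thus (i) follows from (ii), which we now prove.

For $k\ge1$, let $U_k$ be the nonempty open set of points $x$ with $x,F(x),\dots,F^{2k}(x)\in U$. Put
\[
V_k^\circ:=\{(x,F^{2k}(x)):x\in U_k\}\subset\PP^M\times\PP^M\subset\PP^n,
\]
where the last inclusion is the Segre embedding and $n=M^2+2M$. The closure $V_k$ of $V_k^\circ$ is irreducible, and $V_k^\circ=V_k\cap(U_k\times\PP^M)$ is open in it. If $F$ is generically given by forms of degree $e$, then $V_k$ is the image of $X$ under a rational map given by forms of degree $e^{2k}+1$. Therefore
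\begin{equation}\label{eq3}
\deg V_k\le(e^{2k}+1)^N\deg X\le\Lambda^k,
\end{equation}
where $\Lambda$ does not depend on $k$.

We claim that every irreducible subvariety $S\subset V_k$ of positive dimension that meets $V_k^\circ$ satisfies
\begin{equation}\label{eq4}
\deg S\ge(\theta/2)^k.
\end{equation}
Replacing $S$ by a component of a general linear section, we may assume that it is a curve. Let $\Gamma$ be its normalization, and let $\xi:\Gamma\to X$ be the first projection. For $0\le j\le2k$, the map $F^j\circ\xi$ extends to a morphism $\Gamma\to X$. It is not constant, because $F$ has finite fibers on $U$. Let $e_j\ge1$ be the degree of the pull-back of $\OO(1)$ by this morphism, so that $\deg S=e_0+e_{2k}$. If $w\in\Gamma(\Qb)$ and $h(\xi(w))\to\infty$, then $h(F^j(\xi(w)))/h(\xi(w))\to e_j/e_0$ \cite[Prop.~B.3.5]{HS}. All but finitely many $w$ have $\xi(w)\in U_k$, so \eqref{eq1} implies that
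\[
e_{j+1}+e_{j-1}\ge\theta e_j,\qquad 0<j<2k.
\]
Set $u_j:=e_{k+j}+e_{k-j}$. Then $u_0\ge2$, $u_1\ge(\theta/2)u_0$, and $u_{j+1}\ge\theta u_j-u_{j-1}$ for $0<j<k$. By induction, $u_{j+1}\ge(\theta-1)u_j\ge(\theta/2)u_j$ for these $j$. Since $\deg S=u_k$, this proves \eqref{eq4}.

Let $K$ be a number field of definition for $X$ and $F$. Put $D':=2[K:\Q]D$ and $H':=2\max(H,c/(\theta-2))$. If $x$ is counted in (ii), then by \eqref{eq2} the point $(x,F^{2k}(x))\in V_k^\circ$ has degree at most $D'$ and height at most $H'$, for every $k$. Choose the least $k\ge1$ such that $(\theta/2)^k>(D'H')^{\kappa_0}$, where $\kappa_0=\kappa_0(n)$, and apply Theorem \ref{thm6} to $V_k$. By \eqref{eq4}, each of the resulting subvarieties that meets $V_k^\circ$ is a single point. So by \eqref{eq3} there are at most $(\Lambda^kD'H')^{\kappa_0}$ points $x$. Finally, $\Lambda^k\le\Lambda(D'H')^{\kappa_0\log\Lambda/\log(\theta/2)}$ by the choice of $k$, and (ii) follows.

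\medskip
\noindent{\em Proof of Corollary \ref{cor3}.} Let $f$ be a regular automorphism, with $d=\deg f\ge2$ and $d'=\deg f^{-1}\ge2$. Kawaguchi \cite{Ka2} and Lee \cite{Le} proved that
\[
\frac{h(f(x))}{d}+\frac{h(f^{-1}(x))}{d'}\ge\Bigl(1+\frac1{dd'}\Bigr)h(x)-O(1),\qquad x\in\A^N(\Qb).
\]
This gives \eqref{eq1} with $X=\PP^N$, $U=\A^N$, $F=f$ and $\theta=2+2/(dd')$.

Now let $f$ be a surface automorphism of entropy $\log\lambda>0$. By \cite{Ka1}, the union $E$ of its periodic curves is Zariski closed and proper. Moreover, there is a Weil height $\hat h$, attached to the sum of an ample $\R$-divisor and an effective $\R$-divisor supported on $E$, such that
\[
\hat h\circ f^\ell+\hat h\circ f^{-\ell}=(\lambda^\ell+\lambda^{-\ell})\hat h,\qquad \ell\ge1.
\]
Hence $c_1h-c_2\le\hat h\le c_3h+c_2$ on the invariant set $U:=X\setminus E$, with positive constants $c_i$. It follows that \eqref{eq1} holds for $F=f^\ell$ with $\theta=c_1\lambda^\ell/c_3$, and this exceeds $2$ for large $\ell$. In both cases we conclude by Theorem \ref{thm2}.

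\medskip
\noindent{\em Proof of Theorem \ref{thm4}.} Extend $p_i,a_i,d_i$ periodically in $i$, and let $b_i$ be the leading coefficient of $p_i$. For $z=(x_0,x_1)$, define
\begin{equation}\label{eq5}
x_{j+1}=p_j(x_j)-a_jx_{j-1},\qquad j\ge1,
\end{equation}
so that $f^k(z)=(x_{kt},x_{kt+1})$. Suppose that $z$ is periodic, and let $v$ be a place of $K(z)$. Put $R_v:=\max(1,\max_j|x_j|_v)$, and let $A_v$ be the maximum of $1$ and the absolute values at $v$ of the $a_i$ and of the coefficients of the $p_i$. Let $\epsilon_v=d+2$ if $v$ is archimedean, and $\epsilon_v=1$ otherwise. If $R_v>1$, we take $j\ge1$ with $|x_j|_v=R_v$, and \eqref{eq5} gives $|b_j|_vR_v^{d_j}\le\epsilon_vA_vR_v^{d_j-1}$. Thus in all cases
\[
R_v\le\epsilon_vA_v\prod_{i=1}^t\max(1,|b_i|_v^{-1}).
\]
Taking logarithms and summing over $v$ with the usual weights, we find that every point of the orbit has height at most $\log(d+2)+(t+1)h(f)\le d(1+h(f))$.

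Let $V_k^\circ\subset\A^2\times\A^2$ be the graph of $f^{2k}$. Its closure $V_k\subset\PP^2\times\PP^2\subset\PP^8$ has degree at most $(d^{2k}+1)^2$. We claim that an irreducible subvariety $S\subset V_k$ of positive dimension that meets $V_k^\circ$ has $\deg S\ge d^k$. As before, we may assume that $S$ is a curve, and we view the $x_j$ as rational functions on it. Since $f^k$ is invertible, $x_{kt}$ and $x_{kt+1}$ are not both constant. Take a point of the normalization at which one of them has a pole, and put $o_j:=-\operatorname{ord}x_j$ at this point. If $o_{kt+1}\ge o_{kt}$, then \eqref{eq5} gives inductively $o_{j+1}=d_jo_j$ for $j>kt$, so that $o_{2kt+1}\ge d^k$. Otherwise $o_{j-1}=d_jo_j$ for $1\le j\le kt$, so that $o_0\ge d^k$. In either case a coordinate of $\A^2\times\A^2$ has a pole of order at least $d^k$ on $S$, which proves the claim.

Put $D':=2D$, $H':=2d(1+h(f))$ and $B:=(D'H')^{\kappa_0}$, where $\kappa_0=\kappa_0(8)$. Choose $k\ge1$ with $B<d^k\le dB$, and apply Theorem \ref{thm6} to the points $(z,f^{2k}(z))\in V_k^\circ$. By the claim, their number is at most $(4d^4B^4D'H')^{\kappa_0}$. Since $d\ge2$, this is bounded by an absolute power of $dD(1+h(f))$.

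\medskip
\noindent{\em Proof of Corollary \ref{cor5}.} We may take $\kappa\ge1$ in Theorem \ref{thm4}. Apply it with $D=d^{\eta n}$, where $\eta=1/(2\kappa)$. This gives the first assertion. The remaining fixed points of $f^n$ are at most $d^n$ in number, and each has more than $d^{\eta n}/[K:\Q]$ conjugates over $K$. As $\eta\le1/2$, the second assertion follows.

\medskip
\noindent{\em Proof of Theorem \ref{thm6}.} The degree of a reducible algebraic set will mean the sum of the degrees of its components. We may assume that $D$ and $H$ are integers. We first prove the theorem for an algebraic set $W\subset\A^n$ of degree $\delta$, and for its points in the real cube $[0,1]^n$. Let $\Sigma$ be the set of algebraic points of this cube with degree at most $D$ and height at most $H$. Set
\[
Q:=3nDH,\qquad m:=2\,n!\,DQ^n,\qquad T:=Qm.
\]
Let $Y\subset\A^n$ be irreducible, of dimension $r$ and degree $\Delta>m$. Note that $1\le r\le n-1$. We will show that $Y\cap\Sigma$ lies on an algebraic subset of $Y$ of dimension less than $r$ and degree at most $(\Delta DH)^{\kappa_1}$, where $\kappa_1\ge1$ depends only on $n$.

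A general linear map $\A^n\to\A^{r+1}$ sends $Y$ onto a dense subset of a hypersurface of degree $\Delta$. No nonzero polynomial of degree at most $m$ vanishes on this hypersurface. Hence there are $s:=\binom{m+r+1}{r+1}$ monomials $M_1,\dots,M_s$ on $\A^n$, of degree at most $m$, that are linearly independent on $Y$. Our choice of parameters gives
\begin{equation}\label{eq6}
s\ge\frac{m^{r+1}}{n!}\ge2DT^r,\qquad \log s\le(r+1)\log(m+1)\le nm.
\end{equation}

The variety $Y$ is the common zero set of polynomials of degree at most $\Delta$. Thus $Y\cap\R^n$ is the zero set of one real polynomial of degree at most $2\Delta$, and it has real dimension at most $r$. The theorem of Binyamini and Novikov \cite[Thm 1]{BN} states that a semialgebraic subset of $[0,1]^n$ of dimension $\mu$, defined by polynomials whose degrees sum to $\beta\ge2$, is covered by the images of at most $\beta^{O_n(1)}T^\mu$ maps $\phi$ from $(0,1)^\mu$ into it, which are of class $C^T$ and whose coordinates satisfy $|\partial^\alpha\phi_j|\le\alpha!$ for $|\alpha|\le T$. We apply it to $Y\cap[0,1]^n$, adding dummy variables if $\mu<r$.

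At any point, the Taylor coefficients of $M_j\circ\phi$ up to order $T$ are dominated by those of $\prod_{i=1}^r(1-\tau_i)^{-m}$ at $\tau=0$. Therefore $|\partial^\alpha(M_j\circ\phi)|\le\alpha!\,m^{|\alpha|}$ for $|\alpha|\le T$. Divide $(0,1)^r$ into $(3rm)^r$ equal cubes, and call their images under the maps $\phi$ {\em pieces}. On each small cube, $M_j\circ\phi$ differs from its Taylor polynomial of degree $T-1$ at the center by at most $r^Tm^T(3rm)^{-T}\le e^{-T}$. These Taylor polynomials lie in a space of dimension at most $T^r$. Consequently, for any $u\le s$ points $x_i$ of one piece, the $u\times s$ matrix $(M_j(x_i))$ is the sum of a matrix of rank at most $T^r$ and a matrix with entries bounded by $e^{-T}$. Its own entries are bounded by $1$. So all its singular values are at most $s$, and all but $T^r$ of them are at most $se^{-T}$. The $u$-dimensional volume spanned by its rows is thus at most
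\begin{equation}\label{eq7}
s^u\,e^{-T(u-T^r)}.
\end{equation}
This bound is also valid, trivially, when $u<T^r$.

Now take $x_1,\dots,x_s\in\Sigma$ in one piece, and suppose that $\Theta:=\det(M_j(x_i))\ne0$. Let $L\subset\C$ be a Galois number field that contains all their coordinates. For $\sigma\in\operatorname{Gal}(L/\Q)$, let $u(\sigma)$ be the number of indices $i$ with $\sigma x_i=x_i$. The mean of $u(\sigma)$ over the Galois group equals $\sum_i1/\deg x_i\ge s/D$, however large $L$ may be. We use \eqref{eq7} for the rows fixed by $\sigma$, and bound the other rows by their lengths. Writing $|\cdot|$ for the maximum norm, we get
\[
\log|\sigma\Theta|\le s\log s-T\bigl(u(\sigma)-T^r\bigr)+m\sum_{i=1}^s\log^+|\sigma x_i|.
\]
At a finite place $v$ we have $\log|\Theta|_v\le m\sum_i\log^+|x_i|_v$. The product formula now yields
\[
0\le s\log s-T\Bigl(\frac sD-T^r\Bigr)+msH.
\]
By \eqref{eq6}, and since $n,H\ge2$, it follows that $T\le2Dm(n+H)\le2nDHm$. This contradicts $T=3nDHm$.

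Hence all such determinants vanish. So for each piece there is a nontrivial $\Qb$-linear combination of $M_1,\dots,M_s$ that vanishes at every point of $\Sigma$ in that piece. It does not vanish identically on $Y$. By B\'ezout's theorem, its zero set in $Y$ has dimension less than $r$ and degree at most $m\Delta$. There are at most $\Delta^{O_n(1)}(3rmT)^r$ pieces, and the union of these zero sets is the required subset of $Y$.

Starting from $W$, we replace every component $Y$ of degree greater than $m$ by the subset just constructed, and keep the other components. One such step turns a set of degree $\delta'$ into a set of degree at most $(\delta'DH)^{\kappa_1}$. It also lowers the largest dimension of a component of degree greater than $m$. After at most $n$ steps no such component is left. We have then covered $W\cap\Sigma$ by $(\delta DH)^{O_n(1)}$ irreducible subvarieties of $W$, each of degree at most $m=(DH)^{O_n(1)}$.

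It remains to treat the complex points of $V\subset\PP^n$. Divide them into $n+1$ classes according to a coordinate of largest modulus. For one class, we may work on an affine part $V_0\subset\A^n$ of $V$, with points $x$ such that $|x|\le1$. The point
\[
y:=\Bigl(\frac{1+\Re x_j}2,\frac{1+\Im x_j}2\Bigr)_{1\le j\le n}\in[0,1]^{2n}
\]
is the image of $(x,\bar x)$ under a fixed affine automorphism of $\A^{2n}$ defined over $\Q(i)$. It satisfies $\deg y\le2D^2$ and $h(y)\le2H+\log4\le3H$. Moreover, it lies on the image $W$ of the product of $V_0$ with its complex conjugate, and $\deg W\le\delta^2$. Apply the real case to $W$, and map the resulting subvarieties to $V$ by the affine linear map $y\mapsto x$. The closures of their images are irreducible, have no larger degrees, and contain all the points $x$ of the class. This completes the proof.

\end{document}
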